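\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\1{\mathbf 1}
\def\eps{\epsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{The metric of a log-infinitely divisible multifractal random measure and its KPZ formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M=e^{\omega}dx$ be a non degenerate log-infinitely divisible multifractal random measure on $\R^d$, $d\geq2$, with structure function $\zeta$. We assume that it is built from a smooth radial kernel and from a noise which has all exponential moments and is not bounded from below. We show that, for an exponent $\xi<1/d$ determined by the law of $\omega$, the regularized length metrics $e^{\xi\omega}|dx|$ converge in probability, after normalization, to a geodesic metric $\rho$. For every deterministic Borel set $K$ this metric satisfies the KPZ formula $\zeta(\xi\dim_H^\rho(K))=\dim_H(K)$. This extends the Liouville quantum gravity metric to non Gaussian fields, such as log Poisson fields, in every dimension.
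\end{abstract}

\noindent{\footnotesize{\bf Key words or phrases:} Random metrics, Multifractal random measures, First passage percolation, Hausdorff dimensions.}

\section{Introduction}
Multifractal random measures (MRM) are exponentials of scale invariant infinitely divisible fields \cite{BaMu}. They include Gaussian multiplicative chaos \cite{Kah} and the log Poisson measures of \cite{BaMa}, which correspond to the She--L\'ev\^eque model of turbulence \cite{SL}. On the line, such a measure defines the metric $\rho(x,y)=M([x,y])$. Following the work of Benjamini and Schramm on cascades \cite{BS}, Rhodes and Vargas \cite{RV} proved that the dimensions of a set for $\rho$ and for the Euclidean metric are related by the KPZ formula. In higher dimensions they had no metric at their disposal. They used a notion of dimension defined through the measure, as did Duplantier and Sheffield \cite{DS}.

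The missing metric has since been constructed for the planar Gaussian free field. Ding, Dub\'edat, Dunlap and Falconet \cite{DDDF} proved that its natural approximations are tight, Gwynne and Miller \cite{GM} proved that they converge, and Gwynne and Pfeffer \cite{GP} proved the KPZ formula for the limit. Tightness for Gaussian fields in higher dimensions is due to Ding, Gwynne and Zhuang \cite{DGZ}. These works use Gaussian concentration and the Cameron--Martin theorem and, in the plane, conformal invariance. As far as we know, not even tightness was known for a non Gaussian MRM in a dimension $d\geq2$.

In this work we construct the metric of a log-infinitely divisible MRM in every dimension and prove its KPZ formula. No smallness is required of the intermittency: the measure only has to be non degenerate. The approximations converge in probability, and not only along subsequences.

The main point is to identify the limit. With positive probability, the noise is almost absent from a long range of scales in a given region. There, any two approximations of the metric homogenize to multiples of the Euclidean metric, so their ratio is almost deterministic. We show that geodesics spend a positive fraction of their length in such regions, and this forces any two limits to be proportional.

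Section 2 defines the MRM and section 3 fixes the notation on metrics and dimensions. The two theorems are stated in section 4. Sections 5 and 6 construct the metric, and section 7 proves the KPZ formula.

\begin{remark}
We borrow several ideas. Proving tightness by a self-improving Efron--Stein bound is the scheme of \cite{DF,DDDF}, and the use of chaining in place of planar gluing appears in \cite{DGZ}. Comparing two limits through their optimal Lipschitz constants, and modifying the field to attract a geodesic, is the strategy of \cite{GM}. The covering and counting arguments in proposition \ref{equal} are modelled on \cite{GMloc,DGcomp,DGuniq}. The energy estimate of section 7 follows \cite{BS,RV}.
\end{remark}

\section{Background about MRM in $\R^d$}
Throughout, $d\geq2$. We write $B(x,r)$ for the closed Euclidean ball and $S(x,r)$ for its boundary.

\medskip
\noindent{\bf The noise.} Equip $S^+=\R^d\times(0,\infty)$ with the measure $\theta(ds,dy)=y^{-d-1}ds\,dy$. Let $\mu$ be an independently scattered infinitely divisible random measure on $S^+$ (see \cite{RR}) such that
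$$\E[e^{q\mu(A)}]=e^{\varphi(q)\theta(A)},\qquad \varphi(q)=mq+\frac{\sigma^2q^2}2+\int_{\R^*}(e^{qx}-1-qx)\,\nu(dx).$$

\begin{definition}{\bf The fields and the measure.}
Let $k\geq0$ be a smooth radial function supported in $B(0,1)$, with $k(0)>0$. For $0<l\leq r\leq1$ set
$$\omega_{l,r}(x)=\int_{\R^d\times(l,r]}k\Big(\frac{x-s}y\Big)\mu(ds,dy),\qquad \omega_l=\omega_{l,1}.$$
Then $\E[e^{q\omega_{l,r}(x)}]=(r/l)^{\psi(q)}$, where $\psi(q)=\int\varphi(qk(s))\,ds$. We choose $m$ so that $\psi(1)=0$. The MRM and its structure function are
$$M(dx)=\lim_{l\to0}e^{\omega_l(x)}dx,\qquad \zeta(q)=dq-\psi(q).$$
\end{definition}

This is the cone construction of \cite{BaMu}, with a smooth kernel in place of an indicator function; see \cite{RSV} for general kernels. We make three assumptions.
\begin{itemize}
\item[(A1)] $\varphi(q)<\infty$ for all $q\in\R$.
\item[(A2)] There is $q_0>1$ such that $\zeta(q_0)>d$.
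\item[(A3)] $\sigma>0$, or $\nu((-\infty,0))>0$, or $\int_0^1x\,\nu(dx)=\infty$.
\end{itemize}
(A2) is the usual non degeneracy condition. Since $\zeta$ is concave, it implies that $\zeta$ is an increasing bijection from $[0,1]$ onto $[0,d]$ and that $\zeta>d$ on $(1,q_0]$. (A3) says that the variables $\mu(A)$ are not bounded from below.

\begin{proposition}{\bf Main properties of the fields.}\label{basic}
\begin{enumerate}
\item $\omega_{l,r}$ has a smooth version, obtained by differentiating under the integral.
\item Its restriction to a set $U$ only depends on $\mu$ in $\{(s,y);\ l<y\leq r,\ {\rm dist}(s,U)\leq y\}$.
\item The joint law of the fields is invariant under isometries, and $(\omega_{l,r}(r\,\cdot))_{l\leq r}$ has the law of $(\omega_{l/r})_{l\leq r}$.
\item If $T_1,\dots,T_N$ are continuous increasing functionals of the restriction of $\omega_l$ to a compact set, then $\P(\min_iT_i>t)\geq\prod_i\P(T_i>t)$.
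\end{enumerate}
\end{proposition}
\begin{proof}
Item 1 follows from the Sobolev inequality
\begin{equation}\label{sob}
\sup_{B(0,1)}|f|\leq C\sum_{|\alpha|\leq d}\int_{B(0,2)}|\partial^\alpha f|.
\end{equation}
Items 2 and 3 follow from the definition. By \eqref{sob}, $\omega_l$ is a locally uniform limit in probability of sums $\sum_ik((\cdot-s_i)/y_i)\mu(A_i)$ with disjoint $A_i$. Increasing functions of independent variables are associated, and association is preserved by limits in law \cite{EPW}. This gives item 4.
\end{proof}

\begin{definition}{\bf Blocks.}
For a dyadic cube $Q$ of side $2^{-j}$, $j\geq0$, we call
$$g_Q(x)=\int_{Q\times(2^{-j-1},2^{-j}]}k\Big(\frac{x-s}y\Big)\mu(ds,dy)$$
a block of layer $j$, and we set $\|g_Q\|=\sup|g_Q|+2^{-j}\sup|\nabla g_Q|$. We write $h_Q$ for the same integral with $\theta$ in place of $\mu$.
\end{definition}

The blocks are independent and have the same law up to scaling. The block $g_Q$ vanishes outside the open cube $3Q$, so at most $3^d$ blocks of a layer contribute at any point. The field $\omega_l$ is a sum of blocks, those of the last layer being restricted to $y>l$. The sum of the $h_Q$ over a layer is a constant function.

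\section{Length metrics and Hausdorff dimension}
\begin{definition}{\bf Approximating metrics.}
For $\xi\geq0$ set
$$D_{l,r}(x,y;U)=\inf_P\int_Pe^{\xi\omega_{l,r}(z)}|dz|,\qquad D_l=D_{l,1},$$
where $P$ runs over the rectifiable paths from $x$ to $y$ in $U$. We omit $U$ when $U=\R^d$, and use the same notation for distances between sets. For $L\geq1$ let
$$X_l^L=D_l\big(S(0,L),S(0,2L)\big),\qquad X_l=X_l^1,\qquad a_l=\exp\E[\ln X_l],\qquad \rho_l=D_l/a_l.$$
\end{definition}

We write $\dim_H^\rho$ for the Hausdorff dimension with respect to a metric $\rho$, and $\dim_H$ for the Euclidean one. We use the following classical facts \cite{Mat}.

\begin{lemma}{\bf (Frostman)}
If $K\subset\R^d$ is a Borel set and $0<s<\dim_H(K)$, some compact subset of $K$ carries a probability measure $\gamma$ with $\iint|x-y|^{-s}\gamma(dx)\gamma(dy)<\infty$. Conversely, if $K$ carries a non zero finite measure $\gamma$ with $\iint\rho(x,y)^{-s}\gamma(dx)\gamma(dy)<\infty$, where $\rho$ is a metric inducing the Euclidean topology, then $\dim_H^\rho(K)\geq s$.
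\end{lemma}

\section{The metric and the KPZ formula in dimension $d$}

\begin{theorem}\label{main}
Assume (A1)--(A3). There is exactly one $\xi>0$ such that $a_l=l^{1-d\xi+o(1)}$ as $l\to0$. It satisfies $\xi<1/d$, and for this value the following holds.
\begin{enumerate}
\item As $l\to0$, $\rho_l$ converges in probability, uniformly on compact subsets of $\R^d\times\R^d$. The limit $\rho$ is a.s. a complete geodesic metric which induces the Euclidean topology.
\item For each $r\in(0,1]$ there is a metric $\rho^{(r)}$, independent of $\omega_r$, such that $\rho^{(r)}(r\,\cdot,r\,\cdot)$ has the law of $\rho$ and a.s. the length elements satisfy
\begin{equation}\label{star}
d\rho=\big(r^de^{\omega_r}\big)^\xi\,d\rho^{(r)}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{theorem}\label{kpz}
Assume (A1)--(A3) and let $K\subset\R^d$ be a deterministic nonempty Borel set. Then a.s. $\dim_H^\rho(K)=\delta/\xi$, where $\delta$ is the unique solution in $[0,1]$ of
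$$\zeta(\delta)=\dim_H(K).$$
In particular $(\R^d,\rho)$ has Hausdorff dimension $1/\xi>d$.
\end{theorem}

\begin{remark}
The measure satisfies $dM=r^de^{\omega_r}dM^{(r)}$, where $M^{(r)}(r\,\cdot)$ has the law of $M$. Thus \eqref{star} says that lengths scale like the power $\xi$ of masses. On the line the exponent is $\xi=1$, and theorem \ref{kpz} becomes the formula of \cite{RV}. In the planar Gaussian case, $1/\xi$ plays the role of the dimension of Liouville quantum gravity. As in that case, we have no formula for it.
\end{remark}

\begin{remark}
The smoothness of $k$ and (A1) are stronger than what \cite{RV} needs on the line. Assumption (A3) plays no role in the proof of tightness. It is needed in lemma \ref{blocks}, and we do not prove convergence without it.
\end{remark}

\section{Proof of Theorem \ref{main}: tightness}
The constants $c,C>0$ may change from line to line. They may depend on the model and on parameters already fixed, but never on the cutoff $l$.

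\subsection*{Estimates on the field and choice of $\xi$}

\begin{lemma}\label{field}
Let $R\geq1$, $\eps>0$ and $q\in\R$. The following bounds are uniform in $r\in(0,1]$.
\begin{enumerate}
\item The variables $\|g_Q\|$ (restricted blocks included) and $r\sup_{B(x,Rr)}|\nabla\omega_r|$ have bounded exponential moments of every order.
\item $\E[\sup_{B(x,Rr)}e^{q\omega_r}]\leq Cr^{-\psi(q)-\eps}$. Hence $\E[\sup_{B(0,R)}e^{q\omega_r}]\leq Cr^{-d-\psi(q)-\eps}$.
\item If $r'\leq r\leq r'\ln^3(1/r')$ then, outside an event of probability $Cr'$, we have $|\omega_{r'}(x)-\omega_r(y)|\leq\eps\ln(1/r')$ for all $x,y\in B(0,R)$ with $|x-y|\leq Rr$.
\item If $F$ is a $1$-Lipschitz functional for the supremum norm on $B(0,2)$, then
$$\Var F(\omega_r)\leq\eps\ln^2(1/r)+C,\qquad \P\big(|F(\omega_r)-\E F(\omega_r)|>\eps\ln(1/r)\big)\leq Cr^c,$$
where $c,C$ do not depend on $F$.
\end{enumerate}
\end{lemma}
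\begin{proof}
Since $|\varphi(u)|\leq C|u|$ on bounded sets, we have for $|\alpha|\geq1$
$$\ln\E\big[e^{qr^{|\alpha|}\partial^\alpha\omega_r(x)}\big]=\int_r^1\frac{dy}y\int\varphi\big(q(r/y)^{|\alpha|}\partial^\alpha k(s)\big)ds\leq C.$$
The same bound holds for a block, including for $\alpha=0$. Item 1 follows from \eqref{sob} and the Jensen inequality. Item 2 follows from item 1, the H\"older inequality and the continuity of $\psi$.

For item 3, write $\omega_{r'}=\omega_r+\omega_{r',r}$. By items 1 and 2 and scaling, the supremum of $e^{q|\omega_{r'}(x)-\omega_r(y)|}$ over $x,y$ in a ball of radius $2Rr$ has mean at most $C_q(r/r')^{C_q}$. Take $q$ large and sum over $Cr^{-d}$ balls.

For item 4, let $K$ be the number of layers in $\omega_r$. Write $\omega_r=\omega^-+\omega^+$, where $\omega^+$ is the sum of the blocks with $\|g_Q\|>A$. On a cube of the last layer, $|\omega^+|$ is bounded by a sum of $3^dK$ independent variables $\|g_Q\|\1_{\|g_Q\|>A}$. Given $q>0$, we can therefore choose $A$ so that
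$$\E\Big[\sup_{B(0,2)}e^{q|\omega^+|}\Big]\leq C2^{(d+1)K},$$
with $C$ depending only on $d$. So $|F(\omega_r)-F(\omega^-)|$ is at most $C(K+1)/q$, both in $L^2$ and outside an event of probability $2^{-K}$. The $K$ layers of $\omega^-$ are independent and bounded by $3^dA$. By the bounded differences inequality \cite{BLM},
$$\P\big(|F(\omega^-)-\E F(\omega^-)|>t\big)\leq2e^{-ct^2/(A^2K)}.$$
It remains to take $q$ large.
\end{proof}

\begin{lemma}\label{xi}
Let $\chi(\xi)=\liminf_{l\to0}\ln(a_l/l)/\ln(1/l)$. The equation $\chi(\xi)=d\xi$ has exactly one solution, and it lies in $(0,1/d)$.
\end{lemma}
\begin{proof}
When $\xi$ increases by $t$, the increment of $\ln X_l$ lies between $t\inf_{B(0,2)}\omega_l$ and $t\sup_{B(0,2)}\omega_l$. By item 2 of lemma \ref{field} and the Jensen inequality, $\chi$ is Lipschitz and
$$\chi(\xi+t)\leq\chi(\xi)+t\,\frac{d+\psi(q_0)}{q_0}.$$
The last fraction is smaller than $d$ by (A2), so $\chi(\xi)-d\xi$ is strictly decreasing. It equals $1$ at $\xi=0$. A straight segment gives $a_l\leq\E[X_l]\leq l^{-\psi(\xi)}$. Hence $\chi(1/d)\leq1+\psi(1/d)<1$, because $\psi$ is strictly convex and vanishes at $0$ and $1$.
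\end{proof}

From now on $\xi$ is this solution. We will see at the end of section 6 that the lower limit is a limit. Set $p=q_0/\xi$, so that $p>d$. By (A2) we can fix $\beta,\beta'$ with
$$\frac{d+\psi(q_0)}p<\beta<\beta'<d\xi,\qquad\text{and we set}\quad\kappa=\beta'-\beta.$$
Our aim is to bound
$$V_l=1+\sup_{l\leq l'\leq1}(\Var\ln X_{l'})^{1/2},$$
which is finite by item 4 of lemma \ref{field}. We first bound distances from below and from above, up to factors $e^{CV_l}$.

\subsection*{Lower bounds}

\begin{lemma}\label{perco}
There is $\eps_*=\eps_*(d)>0$ with the following property. Suppose that each site of $\Z^d$ is open with probability at least $1-\eps_*$, and that sites at mutual distances larger than $22d$ have independent states. Attach to each site the closed unit cube centered at it. Then for $t\geq1$, outside an event of probability $Ce^{-ct}$, every path of diameter at least $t$ which starts in the cube of the origin meets the cubes of at least $ct$ open sites.
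\end{lemma}
\begin{proof}
The cubes met by the path contain a self-avoiding chain of $n=\lceil t/(2\sqrt d)\rceil$ touching cubes, starting at the origin. There are at most $3^{dn}$ such chains. The probability that half of the sites of a given chain are not open is at most $2^n\eps_*^{cn}$, with $c=c(d)$.
\end{proof}

Declare $z\in d^{-1}\Z^d$ open if $D_l(S(z,1),S(z,2))\geq a_le^{-CV_l}$. By the Chebyshev inequality, lemma \ref{perco} applies if $C$ is large. A path of diameter larger than $4$ crosses the annulus of each site whose cube it meets, and these annuli have bounded overlap. Summing over $CL^d$ starting cubes and increasing $C$, we get
\begin{equation}\label{linear}
\P\big(X_l^L<La_le^{-CV_l}\big)\leq Ce^{-cL}.
\end{equation}

\begin{lemma}\label{lower}
For $l\leq r\leq1$,
\begin{equation}\label{low}
\P\big(X_l<r^{1-\beta'}a_{l/r}\,e^{-CV_l}\big)\leq Cr^c.
\end{equation}
As a consequence, there is $r_0>0$ such that $r^{1-\beta'}a_{l/r}\leq e^{CV_l}a_l$ whenever $l\leq r\leq r_0$.
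\end{lemma}
\begin{proof}
We may assume that $r$ is small. Let $L=\ln^2(1/r)$ and $\eps=(d\xi-\beta')/4$. Cover $B(0,2)$ by at most $Cr^{-d}$ balls $B(z,Lr)$. Outside an event of probability $Cr^c$, the following three facts hold.
\begin{itemize}
\item For all these $z$, $D_{l,r}(S(z,Lr),S(z,2Lr))\geq Lr\,a_{l/r}e^{-CV_l}$, by \eqref{linear} and scaling.
\item The oscillation of $\omega_r$ on each ball $B(x,8Lr)$, $x\in B(0,2)$, is at most $2\eps\ln(1/r)$, by item 3 of lemma \ref{field}.
\item $X_r\geq r^\eps a_r\geq r^{1-d\xi+2\eps}$, by item 4 of lemma \ref{field} and the choice of $\xi$.
\end{itemize}
Take an optimal path for $X_l$ and let $x_0$ be its starting point. Let $x_{i+1}$ be its first point after $x_i$ at distance $4Lr$ from $x_i$. This defines $x_0,\dots,x_n$, with $n\geq1$. Each of the $n$ pieces crosses one of the above annuli, so
$$X_l\geq Lr\,a_{l/r}e^{-CV_l}\sum_{i<n}\inf_{B(x_i,8Lr)}e^{\xi\omega_r}.$$
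The polygonal line through $x_0,\dots,x_n$ and the endpoint of the path gives
$$X_r\leq8Lr\sum_{i<n}\sup_{B(x_i,8Lr)}e^{\xi\omega_r}.$$
Hence $X_l\geq\frac18r^{2\eps}a_{l/r}e^{-CV_l}X_r$, which proves \eqref{low}. The last assertion follows because $\P(X_l\leq e^{2V_l}a_l)\geq3/4$.
\end{proof}

\subsection*{Upper bounds}
Define
$$\Delta_l(z,r)=\sup_{x,y\in B(z,r)}D_l(x,y;B(z,10r)),\qquad \Gamma_l^L(r)=\max_{z\in\frac rd\Z^d\cap B(0,6L)}\Delta_l(z,r),$$
and $\Delta_l=\Delta_l(0,1)$, $\Gamma_l=\Gamma_l^1$. For $r\leq1$ we have
\begin{equation}\label{link}
D_l(x,y;B(x,11r))\leq\Gamma_l^L(r)\qquad\text{if }x\in B(0,5L)\text{ and }|x-y|\leq r/2.
\end{equation}
Write $\omega_l=\omega_r+\omega_{l,r}$ and bound the maximum of the $p$-th powers by their sum. Independence, scaling and item 2 of lemma \ref{field} give
\begin{equation}\label{gamma}
\|\Gamma_l^L(r)\|_p\leq CL^{d/p}r^{1-\beta}\|\Delta_{l/r}\|_p\qquad(l\leq r\leq1).
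\end{equation}

We also need to prescribe, approximately, the endpoints of a crossing. For $|u-v|=L$ and $0<\delta<1/4$ let
$$T^{L}_\delta(u,v)=D_l\big(B(u,\delta L),B(v,\delta L);B(u,2L)\big).$$
By isotropy its law does not depend on $(u,v)$. Stop an optimal path for $X_l^L$ when it first reaches distance $L$ from its starting point. This shows that $X_l^L$ is at least the minimum of $T^L_\delta$ over a deterministic family of $N(\delta)$ pairs. Item 4 of proposition \ref{basic} then gives the ``square root trick''
\begin{equation}\label{sqrt}
\P\big(T^L_\delta(u,v)>t\big)\leq\P(X_l^L>t)^{1/N(\delta)}.
\end{equation}

\begin{lemma}\label{upper}
We have $\|\Delta_l\|_p\leq e^{CV_l}a_l$.
\end{lemma}
\begin{proof}
We prove two inequalities, for $l\leq\delta\leq1/100$ and $\eps>0$, in which $C$ depends on neither $\delta$ nor $\eps$:
\begin{align}
\|\Delta_l\|_p&\leq C\delta^{1-\beta}\|\Delta_{l/\delta}\|_p+C_\delta\|\Delta_{l/\delta}\|_{p/2},\label{R1}\\
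\|\Delta_l\|_{p/2}&\leq C\delta^{1-\beta}\|\Delta_{l/\delta}\|_p+\eps\|\Delta_l\|_p+e^{C_{\delta,\eps}V_l}a_l.\label{R2}
\end{align}
Let $x,y$ run over a finite $\delta$-dense subset of $B(0,1)$.

For \eqref{R1}, translate the segment $[x,y]$ by $\pm20\delta e$, where $e$ is a unit vector orthogonal to it. Cover each translate by a chain of at most $C/\delta$ balls $B(z,\delta)$ centered on it. Let $Y^\pm$ be the sum over the chain of the $D_{l,\delta}$-diameters of $B(z,\delta)$ within $B(z,10\delta)$. The variables $Y^+$ and $Y^-$ are independent, so
$$\E[\min(Y^+,Y^-)^p]\leq\E[(Y^+)^{p/2}]\,\E[(Y^-)^{p/2}]\leq C\|\Delta_{l/\delta}\|_{p/2}^p.$$
By \eqref{link},
$$\Delta_l\leq C\Gamma_l(\delta)+\sup_{B(0,10)}e^{\xi\omega_\delta}\ \max_{x,y}\min(Y^+,Y^-).$$
The last two factors are independent, and \eqref{R1} follows from \eqref{gamma}.

For \eqref{R2}, choose for each pair $x,y$ a point $v$ at distance $1$ from both. By \eqref{sqrt} and the Chebyshev inequality, all the variables $T^1_\delta(x,v)$ and $T^1_\delta(y,v)$ are at most $t=e^{C_{\delta,\eps}V_l}a_l$, outside an event $E$ of probability at most $\eps^p$. On $E^c$ we have $\Delta_l\leq2t+C\Gamma_l(\delta)$. Moreover $\|\Delta_l\1_E\|_{p/2}\leq\eps\|\Delta_l\|_p$ by the H\"older inequality. This proves \eqref{R2}.

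Now fix $l$ and $\delta\leq\min(r_0,1/100)$. For the integers $j\geq0$ such that $l_j=l\delta^{-j}\leq1$, set $u_j=\delta^{j(1-\beta')}\|\Delta_{l_j}\|_p$, and let $u=\max_ju_j<\infty$. By lemma \ref{lower}, $\delta^{j(1-\beta')}a_{l_j}\leq e^{CV_l}a_l$. Let $n\geq1$. If $l_j\leq\delta^{n+1}$, apply \eqref{R1} at $l_j$, and then \eqref{R2} at $l_{j+1}$ with $\delta^n$ in place of $\delta$. We obtain
$$u_j\leq\big(C\delta^\kappa+C_\delta(\delta^{n\kappa}+\eps)\big)u+e^{C_{\delta,n,\eps}V_l}a_l.$$
This also holds if $l_j>\delta^{n+1}$, since then $\|\Delta_{l_j}\|_p\leq C_{\delta,n}a_{l_j}$. Choose $\delta$, and then $n$ and $\eps$, so that the coefficient of $u$ is at most $1/2$. Then $u_0\leq u\leq e^{CV_l}a_l$.
\end{proof}

\subsection*{The variance}

\begin{proposition}\label{var}
We have $\sup_lV_l<\infty$. Moreover $\sup_l\Var\ln X_l^L\to0$ as $L\to\infty$.
\end{proposition}
\begin{proof}
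Let $Z=\ln X_l^L$. Let $Z_Q$ be its value when $g_Q$ is replaced by an independent copy $g'_Q$. The Efron--Stein inequality \cite{BLM} bounds $\E[\Var(Z\,|\,\omega_{2^{-K}})]$ by the sum of $\E[(Z_Q-Z)_+^2]$ over the blocks of the layers $j\geq K$.

Take an optimal path, and let $s_Q$ be the fraction of its $D_l$-length which lies in $3Q$. Using the same path in the new field, we get $Z_Q-Z\leq s_Qe^{\|g_Q\|+\|g'_Q\|}$. In layer $j$ we have $\sum_Qs_Q\leq3^d$. By optimality and \eqref{link}, we also have $s_Q\leq C\Gamma_l^L(2^{-j})/X_l^L$. Only $C(L2^j)^d$ blocks of this layer matter, and $e^{\|g_Q\|}$ has moments of all orders. So for every $\eps>0$ the Cauchy--Schwarz inequality gives
\begin{equation}\label{ES}
\E[\Var(Z\,|\,\omega_{2^{-K}})]\leq C_\eps\sum_{j\geq K,\ 2^{-j}>l}(L2^j)^\eps\sqrt{e_j},\qquad e_j=\E\Big[1\wedge\frac{\Gamma_l^L(2^{-j})}{X_l^L}\Big].
\end{equation}
Note that $e_j\leq\P(X_l^L<t)+\E[\Gamma_l^L(2^{-j})]/t$ for every $t>0$.

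First take $L=1$. By \eqref{low}, \eqref{gamma} and lemma \ref{upper}, $e_j\leq e^{CV_l}2^{-cj}$. Hence \eqref{ES} is at most $1$ for $K=\lceil C'V_l\rceil$, where $C'$ is a fixed constant. The variable $\E[Z\,|\,\omega_{2^{-K}}]$ is a $1$-Lipschitz functional of $\omega_{2^{-K}}$. By item 4 of lemma \ref{field}, for every $\eps>0$,
$$\Var Z\leq1+\eps K^2+C_\eps.$$
If $2^{-K}\leq l$, this follows from that item directly. With $\eps$ small we get $\Var\ln X_l\leq V_l^2/4+C$ for all $l$. Since $V_l$ is monotone in $l$, it follows that $(V_l-1)^2\leq V_l^2/4+C$. So $V_l$ is bounded.

Now let $L\geq4$. By \eqref{linear}, \eqref{gamma} and the bounds \eqref{ratio} below, which only use the first assertion, $e_j\leq CL^{d/p-1}$. Also $X_l^L$ is at least the minimum of $CL^d$ translates of $X_l$, so \eqref{low} and \eqref{gamma} give $e_j\leq CL^d2^{-cj}$. Since $p>d$, a weighted geometric mean of these two bounds gives $e_j\leq C(L2^j)^{-c}$. We conclude by \eqref{ES} with $K=0$.
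\end{proof}

Let us collect the consequences of the boundedness of $V_l$. For $l\leq r\leq1$,
\begin{equation}\label{ratio}
\|\Delta_l\|_p\leq Ca_l,\qquad cr^\beta a_l\leq a_{l/r}\leq Cr^{\beta'-1}a_l.
\end{equation}
The lower bound on $a_{l/r}$ follows from $a_l\leq\E[X_l]\leq Cr^{-1}\E[\Gamma_l(r)]$. For $r\leq r_0$ the upper bound is in lemma \ref{lower}. For $l\leq r_0<r$ it follows from $a_{l/r}\leq Ca_{l/r_0}$, and for $l>r_0$ it is trivial. Therefore
\begin{equation}\label{tight}
\|\Gamma_l^L(r)\|_p\leq CL^{d/p}r^\kappa a_l\quad(l\leq r\leq1),\qquad \P(X_l^L<cLa_l)\leq Ce^{-cL}.
\end{equation}

\begin{proposition}\label{limits}
Along any sequence $l\to0$, the family $(\rho_l)$ is tight for the locally uniform topology. Every limit in law is a.s. a complete geodesic metric which induces the Euclidean topology.
\end{proposition}
\begin{proof}
Tightness follows from \eqref{link} and \eqref{tight}. Let $\rho$ be a limit. For fixed $z$ and $r\leq1$, the variables $\ln\rho_l(S(z,r),S(z,2r))$ are tight, by scaling, \eqref{ratio} and proposition \ref{var}. So $\rho(x,y)>0$ for all $x\neq y$. By \eqref{tight}, $\rho(0,x)\to\infty$ as $|x|\to\infty$. Hence the continuous metric $\rho$ induces the Euclidean topology, and its closed balls are compact. The same is true of $\rho_l$. The existence of midpoints passes to the limit, so $\rho$ is geodesic.
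\end{proof}

By \eqref{tight} we also know that, for fixed $x,y$, all the $\rho_l$-geodesics from $x$ to $y$ stay in $B(0,R)$ with a probability which tends to $1$ as $R\to\infty$, uniformly in $l$.

\section{Proof of Theorem \ref{main}: convergence}

\subsection*{Homogenization and quiet blocks}
The field $\omega_l$ contains no scale larger than $1$. We first show that $D_l$ is almost deterministic at a large distance $L$, uniformly in $l$. Set $b_l^L=\exp\E[\ln X_l^L]$.

\begin{lemma}\label{homog}
Let $\eta,\eps>0$. If $L$ is large enough then, for every $l\leq1$, we have $b_l^L\geq cLa_l$ and, with probability at least $1-\eps$,
$$e^{-\eta}b_l^L\leq D_l(u,v;B(0,10L))\leq e^\eta b_l^L\qquad\text{for all }u\in B(0,L),\ v\in S(u,L).$$
\end{lemma}
\begin{proof}
By proposition \ref{var}, $X_l^L/b_l^L\to1$ in probability as $L\to\infty$, uniformly in $l$. With \eqref{tight} this gives $b_l^L\geq cLa_l$.

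Write $D=D_l(\cdot,\cdot\,;B(0,10L))$. For small $\delta\geq1/L$, let $G$ be the supremum of $D(x,y)$ over $x,y\in B(0,4L)$ with $|x-y|\leq2\delta L$. Summing translates of $\Delta_l$ along a segment gives $\|D(x,y)\|_p\leq C(1+|x-y|)a_l$ on $B(0,5L)$. Join each point to its nearest points in the grids $2^j\Z^d$, $1\leq2^j\leq\delta L$, successively. The first step costs at most $C\Gamma_l^L(1)$, and there are $C(L2^{-j})^d$ possible steps at level $j$. Hence
$$\|G\|_p\leq Ca_l\sum_{1\leq2^j\leq\delta L}2^j(L2^{-j})^{d/p}\leq C\delta^{1-d/p}b_l^L.$$
Fix $\delta$ so small that $2G\leq(e^{-\eta/2}-e^{-\eta})b_l^L$ with probability at least $1-\eps/2$.

Every pair $(u,v)$ of the statement is within $\delta L$ of one of $C_\delta$ fixed such pairs $(u_0,v_0)$. By \eqref{sqrt}, $T^L_\delta(u_0,v_0)\leq e^{\eta/2}b_l^L$ with probability tending to $1$. Moreover $D(u_0,v_0)\geq D_l(S(z,L),S(z,2L))$ with $z=2u_0-v_0$, and this is at least $e^{-\eta/2}b_l^L$ with probability tending to $1$. We conclude with the inequalities $D(u_0,v_0)-2G\leq D(u,v)\leq T^L_\delta(u_0,v_0)+2G$.
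\end{proof}

\begin{lemma}\label{blocks}
Let $\eps_1\in(0,1)$. There are $m_1\in\R$ and $C_1\geq|m_1|\,\|h_Q\|+1$, and for each $H>0$ there is $C_H\geq C_1$, such that each of the following events has positive probability:
\begin{itemize}
\item $g_Q$ is \emph{quiet}: $\|g_Q-m_1h_Q\|\leq\eps_1$;
\item $g_Q$ is \emph{$H$-low}: $g_Q\leq C_1$ on $\R^d$, $g_Q\leq-H$ on $Q$, and $\|g_Q\|\leq C_H$.
\end{itemize}
\end{lemma}
\begin{proof}
By the L\'evy--It\^o decomposition, $\mu$ is the sum of a drift $m(t)\theta$ and of three independent parts: a white noise, the compensated jumps of size at most $t$, and the larger jumps. With positive probability the block contains no large jump. The Gaussian part of $g_Q$ is a centered Gaussian vector in a separable Banach space, so its norm is at most $\eps_1/2$ with positive probability. By \eqref{sob}, the norm of the small jump part has second moment at most $C\int_{|x|\leq t}x^2\nu(dx)$. So, for every small $t$, the first event has positive probability with $m_1=m(t)$.

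For the second event we may ignore the last condition, by taking $C_H$ large. Since $k(0)>0$, the function $h_Q\geq0$ is bounded away from zero on $Q$. If $\sigma>0$, subtracting a large multiple of $h_Q$ from a quiet block is an absolutely continuous change, by the Cameron--Martin theorem. If $\nu((-\infty,0))>0$, so is the addition of finitely many negative jumps with positions in prescribed open sets, and these can make the block as negative as we wish on $Q$. In the remaining case of (A3) we have $m(t)\to-\infty$ as $t\to0$, and we use the first event with a smaller $t$.
\end{proof}

\subsection*{Good annuli}
We now compare two cutoffs $l$ and $l'$. Fix $\eta\in(0,1)$. Let $\eps_0=\eps_0(d)$ be small and $C_0$ be large; they are specified in lemma \ref{many}. We then choose, in this order:
\begin{itemize}
\item $L$, given by lemma \ref{homog} with $\eps=\eps_*/2$;
\item $\eps_1=\eta/(40\cdot3^dL)$, and $m_1,C_1$ given by lemma \ref{blocks};
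\item a small $\eps_2>0$, and $H=1/(\xi\eps_2)$;
\item a large integer $n$.
\end{itemize}
Set
$$J=\lceil\eps_2n\rceil,\qquad\tau=2^{-n},\qquad\lambda=2^{-n-2J},\qquad\Sigma(t)=\{x;\ ||x|-1|\leq t\}.$$
The \emph{middle layers} are the layers $n\leq j<n+2J$. Their sum is $\omega_{\lambda,\tau}$. We take $\eps_2$ so small that, for large $n$,
\begin{equation}\label{small}
2\cdot3^dJC_1\leq\tfrac\kappa{16}\ln(1/\tau).
\end{equation}

For $l,l'\leq\lambda$ consider the following conditions. Those which involve $l$ are also required with $l'$ in its place, with the same $u,v,O$ in (G4).
\begin{itemize}
\item[(G1)] $D_l(S(0,\frac12),S(0,\frac34))\geq a_l/C_0$, and $D_l(x,y;\Sigma(\frac14))\leq C_0a_l$ for all $x,y\in S(0,1)$.
\item[(G2)] $D_l(x,y;B(x,\tau))\leq\tau^{\kappa/2}a_l$ whenever $x\in\Sigma(\frac14)$ and $|x-y|\leq\tau/40$.
\item[(G3)] For each $x\in\Sigma(\frac14)$, we have $|\omega_\tau(x)|+\tau|\nabla\omega_\tau(x)|\leq n^2$, and the sum of $\|g_Q\|$ over the middle blocks with $x\in3Q$ is at most $\frac\kappa{16}\ln(1/\tau)$.
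\item[(G4)] Every path in $\Sigma(\frac18)$ of diameter at least $\tau$ has a subpath, with endpoints $u,v$, which lies in a ball $O$ of radius $10L\lambda$ and satisfies
$$e^{-\eta}\lambda b^L_{l/\lambda}\leq D_{l,\lambda}(u,v;O)\leq e^\eta\lambda b^L_{l/\lambda}.$$
\end{itemize}

These conditions hold together with probability at least $1-\eps_0$, uniformly in $l,l'$, if the parameters are chosen as above. For (G1) with $C_0$ large, this follows from \eqref{link}, \eqref{tight} and the tightness of the crossing distances used in proposition \ref{limits}. The probabilities of the other conditions tend to $1$ as $n\to\infty$:
\begin{itemize}
\item For (G2), use \eqref{link} and \eqref{tight} with $r=\tau/20$.
\item The first part of (G3) follows from lemma \ref{field}. For the second, use the exponential moment of order $16(d+1)/\kappa$ on each of $C\lambda^{-d}$ cubes. The probability of failure is at most $C^J\tau$, which tends to $0$ if $\eps_2$ is small.
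\item For (G4), declare a site $z\in\frac{L\lambda}d\Z^d$ open if the event of lemma \ref{homog} holds for both fields $\omega_{l,\lambda}(z+\lambda\,\cdot)$ and $\omega_{l',\lambda}(z+\lambda\,\cdot)$. By lemma \ref{perco}, outside an event of probability $C\lambda^{-d}\exp(-c4^J/L)$, every path as in (G4) visits a point $u$ in the cube of an open site $z$ before it has moved a distance $\tau/4$. Let $v$ be its next point at distance $L\lambda$ from $u$, and take $O=B(z,10L\lambda)$.
\end{itemize}

Let $z\in\R^d$, $r\leq1$ and $l,l'\leq\lambda r$. We say that $(z,r)$ is \emph{good} if $r|\nabla\omega_r|\leq C_0$ on $B(z,2r)$, and (G1)--(G4) hold, with cutoffs $l/r$ and $l'/r$, for the image of $\mu$ under $(s,y)\mapsto((s-z)/r,y/r)$. The natural unit of $\rho_l$-length in $B(z,2r)$ is
$$w_l(z,r)=\frac{r\,a_{l/r}}{a_l}\,e^{\xi\omega_r(z)}.$$
If $(z,r)$ is good then, with $C_2=C_0e^{2C_0}$,
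\begin{equation}\label{good}
\rho_l\big(S(z,r/2),S(z,3r/4)\big)\geq w_l(z,r)/C_2,\qquad\diam_{\rho_l}S(z,r)\leq C_2w_l(z,r),
\end{equation}
and the same holds for $l'$. Let $\mathcal R_N=\{2^{-j};\ N<j\leq2N\}$ and $\mathcal Z_r=\frac r{8d}\Z^d$.

\begin{lemma}\label{many}
Let $R\geq1$ and $l,l'\leq\lambda4^{-N}$. Outside an event of probability $C_R2^{-N}$, the following holds for every $u\in B(0,R)$. For at least $0.9N$ radii $r\in\mathcal R_N$, there is $z\in\mathcal Z_r$ such that $(z,r)$ is good and $u\in B(z,r/2)$.
\end{lemma}
\begin{proof}
Fix $u$ in a $4^{-N}/8$-dense subset of $B(0,R)$ with $C_R4^{dN}$ points. Let $z_r$ be the point of $\mathcal Z_r$ nearest to $u$. It suffices to show that $(z_r,r)$ is good for $0.9N$ radii, outside an event of probability $2\cdot2^{-(2d+1)N}$.

Conditions (G1)--(G4) for $(z_r,r)$ only depend on $\mu$ in $\{(s,y);\ r/4\leq|s-u|+y\leq5r\}$. They are therefore independent for radii whose ratios are at least $32$. The probability that they fail for more than $N/20$ radii is at most $2^N\eps_0^{N/100}$. This fixes $\eps_0$.

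Let $G_j$ be the sum of $\|g_Q\|$ over the blocks of layer $j$ such that $3Q$ meets $B(u,3\cdot2^{-j})$. Then
$$\sum_{r\in\mathcal R_N}r\sup_{B(u,3r)}|\nabla\omega_r|\leq\sum_{r\in\mathcal R_N}\ \sum_{2^{-j}>r}r2^jG_j\leq\sum_{j<2N}G_j.$$
The $G_j$ are independent and have bounded exponential moments. So the last sum is at most $CN$ outside an event of probability $2^{-(2d+1)N}$. If $C_0\geq20C$, the gradient condition then fails for at most $N/20$ radii.
\end{proof}

\subsection*{Attracting a geodesic to a quiet shell}
Given $(z,r)$, we modify the noise as follows, in the rescaled coordinates used to define good pairs. We resample independently all the middle blocks such that $Q$ meets $\Sigma(10d\tau)$. A block of a layer $j<n+J$ such that $Q$ meets $\Sigma(\tau)$ is conditioned to be $H$-low. The other resampled blocks are conditioned to be quiet. A hat denotes a quantity computed after this modification.

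The modified configuration has the original law conditioned on an event of probability $p_0>0$, where $p_0$ does not depend on $z,r,l,l'$. So for every functional $F\geq0$,
\begin{equation}\label{cost}
p_0\,\E[\widehat F]\leq\E[F].
\end{equation}
The modification does not change $w_l(z,r)$. Define the deterministic ratio
$$\Theta_r=\frac{b^L_{l'/(\lambda r)}/a_{l'}}{b^L_{l/(\lambda r)}/a_l}.$$

\begin{lemma}\label{attract}
If $n$ is large enough, there is $c_3>0$, independent of $x,y,z,r,l,l'$, with the following property. Suppose that $(z,r)$ is good, that $x,y\notin B(z,2r)$, and that some $\rho_l$-geodesic from $x$ to $y$ meets $B(z,r/2)$. Then $\widehat\rho_l(x,y)\leq\rho_l(x,y)$, and every $\widehat\rho_l$-geodesic from $x$ to $y$ has a subpath in $B(z,2r)$ whose endpoints $u,v$ satisfy
\begin{equation}\label{short}
\widehat\rho_l(u,v)\geq c_3w_l(z,r),\qquad\widehat\rho_{l'}(u,v)\leq e^{4\eta}\Theta_r\,\widehat\rho_l(u,v).
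\end{equation}
\end{lemma}
\begin{proof}
Write $w=w_l(z,r)$ and $\Sigma_t=z+r\Sigma(t\tau)$. In this proof $C$ does not depend on $n$. The modification multiplies the length element by a function $f$. By (G3), \eqref{small} and the inequality $e^{-\xi HJ}\leq\tau$,
\begin{gather*}
f=1\ \text{ outside }\Sigma_{12d},\qquad f\leq\tau^{-\kappa/8}\ \text{ everywhere},\\
f\leq\tau^{1-\kappa/8}\ \text{ on }\Sigma_1,\qquad f\geq\tau^{\kappa/8}\ \text{ outside }\Sigma_{3d}.
\end{gather*}
The last bound holds because the low blocks vanish outside $\Sigma_{3d}$.

By (G2), each point of $\Sigma_{12d}$ is joined to $S(z,r)$ by a path of $\rho_l$-length at most $C\tau^{\kappa/2}w$. Any two points of $S(z,r)$ are joined within $\Sigma_1$ by a path of $\rho_l$-length at most $C\tau^{\kappa/2-1}w$. Therefore
\begin{equation}\label{cheap}
\diam_{\widehat\rho_l}\Sigma_{12d}\leq C\tau^{3\kappa/8}w.
\end{equation}
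By \eqref{good}, the original geodesic has length at least $w/C_2$ between its first and last visits to $\Sigma_{12d}$. Replacing this part, we get for large $n$
\begin{equation}\label{gain}
\widehat\rho_l(x,y)\leq\rho_l(x,y)-w/(2C_2).
\end{equation}

Let $P$ be a $\widehat\rho_l$-geodesic from $x$ to $y$, and suppose that it avoids $\Sigma_{3d}$. By \eqref{cheap} and the lower bound on $f$, its part between its first and last visits to $\Sigma_{12d}$, if any, has $\rho_l$-length at most $C\tau^{\kappa/4}w$. Then $\rho_l(x,y)\leq\widehat\rho_l(x,y)+C\tau^{\kappa/4}w$, which contradicts \eqref{gain} for large $n$.

So $P$ meets $\Sigma_{3d}$, and it has a subpath of diameter at least $\tau r$ in $\Sigma_{8d}$. Apply (G4) to this subpath; this condition only concerns layers which were not modified. We obtain points $u,v$ and a ball $O\subset\Sigma_{9d}$ of radius $10L\lambda r$.

All the middle blocks which contribute on $\Sigma_{9d}$ were resampled. In each of the last $J$ middle layers they are quiet, and the functions $m_1h_Q$ add up to a constant. Hence, on $\Sigma_{9d}$ and for large $n$,
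$$\lambda r|\nabla\widehat\omega_{\lambda r}|\leq\lambda C_0+n^24^{-J}+3^dC_H2^{-J}+3^d\eps_1\leq\frac\eta{20L}.$$
So $\widehat\omega_{\lambda r}$ oscillates by at most $\eta$ on $O$. Set $W=\lambda r\,e^{\xi\widehat\omega_{\lambda r}(u)}$. The subpath from $u$ to $v$ is a $\widehat\rho_l$-geodesic and lies in $O$, so (G4) gives
$$\widehat\rho_l(u,v)\geq e^{-2\eta}W\,b^L_{l/(\lambda r)}/a_l,\qquad\widehat\rho_{l'}(u,v)\leq e^{2\eta}W\,b^L_{l'/(\lambda r)}/a_{l'}.$$
This proves the second inequality in \eqref{short}. For the first, note that
$$\widehat\omega_{\lambda r}(u)\geq\omega_r(z)-2C_0-n^2-2\cdot3^dJC_H,$$
and that $b^L_{l/(\lambda r)}\geq c\lambda^\beta a_{l/r}$ by lemma \ref{homog} and \eqref{ratio}.
\end{proof}

\subsection*{Identification of the limit}

\begin{proposition}\label{equal}
Let $l_i,l_i'\to0$ be such that $(\rho_{l_i},\rho_{l'_i})$ converges in law to $(\rho,\rho')$. Then $\rho=\rho'$ a.s.
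\end{proposition}
\begin{proof}
We write $l,l'$ for $l_i,l'_i$. Let $o_N$ be the supremum of $\rho_l(u,v)+\rho_{l'}(u,v)$ over $u,v\in B(0,R+2)$ with $|u-v|\leq2^{2-N}$. By \eqref{tight}, for fixed $R$ it tends to $0$ in probability as $N\to\infty$, uniformly over $l,l'\leq\lambda4^{-N}$.

\medskip
\noindent\emph{Step 1: the two limits are Lipschitz equivalent.} The ratio $t_r=w_{l'}(z,r)/w_l(z,r)$ is deterministic and does not depend on $z$. Let $t$ be a median of $(t_r)_{r\in\mathcal R_N}$. On the event of lemma \ref{many}, every point of $B(0,R)$ lies in $B(z,r/2)$ for some good $(z,r)$ with $t_r\leq t$.

Let $P\subset B(0,R)$ be a $\rho_l$-geodesic from $x$ to $y$, and set $u_0=x$. Given $u_j$, choose such a pair $(z_j,r_j)$ for $u_j$, and let $u_{j+1}$ be the next point of $P$ on $S(z_j,r_j)$. Stop when there is none. By \eqref{good}, the completed steps satisfy $\sum_jw_l(z_j,r_j)\leq C_2\rho_l(x,y)$.

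The corresponding balls $B(z_j,r_j)$ have a connected union. Keep only those which are maximal for inclusion. Two of them which intersect have intersecting boundaries. So their boundaries contain a chain of spheres which goes from within $2^{1-N}$ of $x$ to within $2^{1-N}$ of $y$. By \eqref{good} for $l'$, and then by symmetry,
$$\rho_{l'}(x,y)\leq C_2^2\,t\,\rho_l(x,y)+2o_N,\qquad\rho_l(x,y)\leq C_2^2\,t^{-1}\rho_{l'}(x,y)+2o_N,$$
provided that the geodesics of both metrics stay in $B(0,R)$.

Let $N$ and $i=i(N)$ tend to infinity along a sequence on which $t$ converges in $[0,\infty]$, and then let $R\to\infty$. Since $\rho$ and $\rho'$ are metrics, the limit of $t$ is neither $0$ nor $\infty$. So there are smallest deterministic constants $C_*,C'_*\in(0,\infty)$ such that a.s. $\rho'\leq C_*\rho$ and $\rho\leq C'_*\rho'$.

\medskip
\noindent\emph{Step 2: for $N$ large, and then $i$ large, more than half of the radii $r\in\mathcal R_N$ satisfy $\Theta_r\geq e^{-5\eta}C_*$.} Let $\eps>0$ be small; how small will only depend on $d,\eta,p_0,C_2,c_3$. By the minimality of $C_*$, there are deterministic points $x\neq y$ such that
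$$\pi=\P\big(\rho'(x,y)>(1-\eps)C_*\rho(x,y)\big)>0.$$
After increasing $\eps$ slightly, we may assume that equality has probability zero. Consider the events
$$G=\{\rho_{l'}(x,y)-o_N\geq(1-\eps)C_*\rho_l(x,y)\},\qquad G'=\{\rho_{l'}(x,y)\geq(1-\eps)C_*\rho_l(x,y)\}.$$
Take $R$, then $N$, then $i$ large. Both events then have probability between $0.99\pi$ and $1.01\pi$. Moreover there is an event $G_0$, of probability at least $1-\pi/100$, on which the conclusion of lemma \ref{many} holds, the $\rho_l$-geodesics from $x$ to $y$ stay in $B(0,R)$, and $2o_N\leq\rho_l(x,y)/100$.

Let $r\in\mathcal R_N$ and $z\in\mathcal Z_r\cap B(0,R+1)$. Let $E_z$ be the event that the hypotheses of lemma \ref{attract} hold. Let $E'_z$ be the event that every $\rho_l$-geodesic from $x$ to $y$ has a subpath in $B(z,2r)$ which satisfies \eqref{short} without the hats. Set
$$U_r=\sum_z\1_{E_z}\frac{w_l(z,r)}{\rho_l(x,y)},\qquad U'_r=\sum_z\1_{E'_z}\frac{w_l(z,r)}{\rho_l(x,y)}.$$
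The modification at $(z,r)$ only acts in $B(z,2r)$, so $\widehat\rho_{l'}(x,y)\geq\rho_{l'}(x,y)-o_N$. By lemma \ref{attract}, it sends $E_z\cap G$ into $E'_z\cap G'$ and does not increase $\rho_l(x,y)$ there. Applying \eqref{cost} for each $z$ and summing, we get
\begin{equation}\label{count}
\E[U'_r\1_{G'}]\geq p_0\,\E[U_r\1_G].
\end{equation}

We bound the right side from below. Work on $G_0$ and take a geodesic. The points of this geodesic at Euclidean distance more than $2^{2-N}$ from $x$ and $y$ carry $99\%$ of its length. For $90\%$ of the radii, each of them lies in a ball $B(z,r/2)$ for which $E_z$ holds. By \eqref{good}, the geodesic has length at most $C_2w_l(z,r)$ in such a ball. Hence $N^{-1}\sum_r\min(1,C_2U_r)\geq0.89$ on $G_0$. The numbers $\E[\min(1,C_2U_r)\1_G]$ thus have average at least $0.87\pi$, and each is at most $1.01\pi$. So, for more than half of the radii,
\begin{equation}\label{half}
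\E[U_r\1_G]\geq\pi/(2C_2).
\end{equation}

Now suppose that $\Theta_r<e^{-5\eta}C_*$. The balls $B(z,2r)$, $z\in\mathcal Z_r$, can be split into $C_d$ families of disjoint balls. So a geodesic contains disjoint subpaths, of total length at least $c_3U'_r\rho_l(x,y)/C_d$, whose endpoints satisfy $\rho_{l'}(u,v)\leq e^{-\eta}C_*\rho_l(u,v)$. In particular $U'_r\leq C_d/c_3$. The triangle inequality gives
$$\rho_{l'}(x,y)\leq C_*\rho_l(x,y)\Big(1-\frac{U'_r}{C_4}\Big)+C_{R,N}\sup_{B(0,R+2)^2}(\rho_{l'}-C_*\rho_l)_+,\qquad C_4=\frac{C_d}{c_3(1-e^{-\eta})}.$$
The last term tends to $0$ in probability as $i\to\infty$. So on $G'$ we have $U'_r\leq C_4\eps+o(1)$, where $o(1)$ tends to $0$ in probability. Since $U'_r$ is bounded, $\E[U'_r\1_{G'}]\leq2C_4\eps\pi$ for large $i$. If $\eps<p_0/(4C_2C_4)$, this is incompatible with \eqref{count} and \eqref{half}. This proves Step 2.

\medskip
\noindent\emph{Step 3: conclusion.} Exchanging $l$ and $l'$, we see that more than half of the radii satisfy $\Theta_r^{-1}\geq e^{-5\eta}C'_*$. Some radius satisfies both inequalities, so $C_*C'_*\leq e^{10\eta}$. Since $\eta$ is arbitrary, $\rho'=C_*\rho$ a.s. The variables $\ln\rho_l(S(0,1),S(0,2))$ are centered and bounded in $L^2$. So the corresponding variables for $\rho$ and $\rho'$ are centered too, and $C_*=1$.
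\end{proof}

\begin{proof}[End of the proof of theorem \ref{main}]
By propositions \ref{limits} and \ref{equal}, $(\rho_l)$ is Cauchy in probability as $l\to0$. This gives item 1.

Fix $r\leq1$. By scaling, $D_{l,r}/(ra_{l/r})$ converges in probability to a metric $\rho^{(r)}$, which is independent of $\omega_r$ and has the required law. By \eqref{ratio}, the numbers $ra_{l/r}/a_l$ stay in a compact subset of $(0,\infty)$. Let $t$ be their limit along a sequence $l\to0$ on which both metrics converge a.s.

Given $u$ and a neighbourhood of $u$, the geodesics of $D_l$ and $D_{l,r}$ between two points close enough to $u$ stay in this neighbourhood for small $l$. Since $\omega_r$ is continuous, it follows that a.s., for all $u$,
$$\lim_{v,v'\to u,\ v\neq v'}\frac{\rho(v,v')}{\rho^{(r)}(v,v')}=t\,e^{\xi\omega_r(u)}.$$
This determines $t$, and shows that $d\rho=te^{\xi\omega_r}d\rho^{(r)}$.

Thus $a_{l/r}/a_l$ has a positive finite limit for every $r$. By Karamata's theory \cite[Chapter 1]{BGT}, the measurable function $l\mapsto a_l$ is regularly varying: there is $\chi_0$ such that $t=r^{\chi_0}$ for all $r$ and $a_l=l^{1-\chi_0+o(1)}$. So $\chi_0=\chi(\xi)=d\xi$. This gives item 2 and the asymptotics of $a_l$. The uniqueness of $\xi$ follows from lemma \ref{xi}.
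\end{proof}

\section{Proof of Theorem \ref{kpz}}

\begin{lemma}
For $q\in(0,q_0]$, $\eps>0$ and $r\leq1$, we have $\E[(\diam_\rho B(x,r))^{q/\xi}]\leq Cr^{\zeta(q)-\eps}$. As a consequence, a.s. $\dim_H^\rho(K)\leq\delta/\xi$.
\end{lemma}
\begin{proof}
The $\rho_l$-diameter of $B(x,r)$ is at most $\sup_{B(x,10r)}e^{\xi\omega_r}$ times an independent copy of $r\Delta_{l/r}/a_l$. We know that $q/\xi\leq p$ and that $ra_{l/r}/a_l\to r^{d\xi}$. So the bound follows from lemma \ref{field}, \eqref{ratio} and the Fatou lemma.

If $q\in(\delta,q_0]$, then $\zeta(q)-\eps>\dim_H(K)$ for small $\eps$. So $K$ has deterministic covers by balls $B(x_i,r_i)$ for which $\sum_ir_i^{\zeta(q)-\eps}$ is arbitrarily small. Along a sequence of such covers, $\sum_i(\diam_\rho B(x_i,r_i))^{q/\xi}\to0$ a.s. Hence $\dim_H^\rho(K)\leq q/\xi$.
\end{proof}

\begin{proposition}
If $0<q<\delta$, then a.s. $\dim_H^\rho(K)\geq q/\xi$.
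\end{proposition}
\begin{proof}
Let $s=q/\xi$, and choose $\eps>0$ with $\zeta(q)+s\eps<\dim_H(K)$. By the Frostman lemma, there is a probability measure $\gamma_0$ on a compact set $K_0\subset K$, of diameter at most $1$, such that
$$\iint|x-y|^{-\zeta(q)-s\eps}\gamma_0(dx)\gamma_0(dy)<\infty.$$
In this proof $l$ and $r$ are of the form $2^{-j}$. The measures $\gamma_l=l^{\psi(q)}e^{q\omega_l}\gamma_0$ form a martingale, so a.s. they converge weakly to a measure $\gamma$ on $K_0$.

Given $x,y\in K_0$, let $r$ be the smallest dyadic scale with $r\geq\max(l,|x-y|/4)$. Set
$$F_l(x,y)=r^\eps\big(r^de^{\omega_r(x)}\big)^\xi,\qquad I_l=\iint F_l(x,y)^{-s}\gamma_l(dx)\gamma_l(dy).$$
Either $r=l$ or $|x-y|>2r$. In both cases $\omega_{l,r}(x)$ and $\omega_{l,r}(y)$ are independent. Therefore
$$\E\big[F_l(x,y)^{-s}\,l^{2\psi(q)}e^{q\omega_l(x)+q\omega_l(y)}\big]=r^{-s\eps-dq+2\psi(q)}\,\E[e^{q\omega_r(y)}]=r^{-\zeta(q)-s\eps},$$
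and $\sup_l\E[I_l]<\infty$.

We check that $\gamma\neq0$. Let $Y_r=\sup_{K_0}r^de^{\omega_r}$ and $Y=\sup_rY_r$. By lemma \ref{field} and (A2), $\E[Y_r^{q_0}]\leq Cr^c$. So $\E[Y]<\infty$, and $Y_r\to0$ a.s. Since $\gamma_l(K_0)^2\leq I_lY^q$, the H\"older inequality gives
$$\E\big[\gamma_l(K_0)^{2/(1+q)}\big]\leq\E[I_l]^{1/(1+q)}\,\E[Y]^{q/(1+q)}.$$
As $q<1$, the martingale $\gamma_l(K_0)$ is uniformly integrable, and $\gamma\neq0$ with positive probability. This is a tail event of the independent layers, so it has probability $1$.

It remains to compare $F_l$ with $\rho$. For small $r$, let $L=\ln^2(1/r)$ and $r'=r/(2L)$. Cover $K_0$ by $Cr^{-d}$ balls $B(z,r/2)$. By \eqref{tight} and scaling, $\rho^{(r')}(S(z,r/2),S(z,r))\geq1$ for all these $z$, outside an event of probability $Cr^{-d}e^{-cL}$. Now use \eqref{star} at scale $r'$, item 3 of lemma \ref{field} and the Borel--Cantelli lemma. They give a random $c>0$ such that, for all $r$,
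$$\rho(x,y)\geq c\,r^\eps\big(r^de^{\omega_r(x)}\big)^\xi\qquad\text{whenever }x,y\in K_0\text{ and }|x-y|>2r.$$
So $F_l\leq\max(\rho/c,Y_l^\xi)$ on $K_0^2$. For each $t>0$, the weak convergence of $\gamma_l$ then yields
$$\iint\max(\rho(x,y)/c,t)^{-s}\gamma(dx)\gamma(dy)\leq\liminf_{l\to0}I_l.$$
The right side is a.s. finite by the Fatou lemma. Let $t\to0$ and apply the Frostman lemma.
\end{proof}

Theorem \ref{kpz} follows by letting $q$ increase to $\delta$.

\begin{thebibliography}{99}\small
\bibitem{BaMu} E. Bacry, J.-F. Muzy, Log-infinitely divisible multifractal processes, \emph{Comm. Math. Phys.} 236 (2003).
\bibitem{BaMa} J. Barral, B. Mandelbrot, Multifractal products of cylindrical pulses, \emph{Probab. Theory Related Fields} 124 (2002).
\bibitem{BS} I. Benjamini, O. Schramm, KPZ in one dimensional random geometry of multiplicative cascades, \emph{Comm. Math. Phys.} 289 (2009).
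\bibitem{BGT} N. Bingham, C. Goldie, J. Teugels, \emph{Regular Variation}, Cambridge University Press, 1987.
\bibitem{BLM} S. Boucheron, G. Lugosi, P. Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.
\bibitem{DDDF} J. Ding, J. Dub\'edat, A. Dunlap, H. Falconet, Tightness of Liouville first passage percolation for $\gamma\in(0,2)$, \emph{Publ. Math. IH\'ES} 132 (2020).
\bibitem{DGcomp} J. Ding, E. Gwynne, Up-to-constants comparison of Liouville first passage percolation and Liouville quantum gravity, \emph{Sci. China Math.} 66 (2023).
\bibitem{DGuniq} J. Ding, E. Gwynne, Uniqueness of the critical and supercritical Liouville quantum gravity metrics, \emph{Proc. Lond. Math. Soc.} 126 (2023).
\bibitem{DGZ} J. Ding, E. Gwynne, Z. Zhuang, Tightness of exponential metrics for log-correlated Gaussian fields in arbitrary dimension, arXiv preprint (2023).
\bibitem{DF} J. Dub\'edat, H. Falconet, Liouville metric of star-scale invariant fields: tails and Weyl scaling, \emph{Probab. Theory Related Fields} 176 (2020).
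\bibitem{DS} B. Duplantier, S. Sheffield, Liouville quantum gravity and KPZ, \emph{Invent. Math.} 185 (2011).
\bibitem{EPW} J. Esary, F. Proschan, D. Walkup, Association of random variables, with applications, \emph{Ann. Math. Statist.} 38 (1967).
\bibitem{GMloc} E. Gwynne, J. Miller, Local metrics of the Gaussian free field, \emph{Ann. Inst. Fourier} 70 (2020).
\bibitem{GM} E. Gwynne, J. Miller, Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$, \emph{Invent. Math.} 223 (2021).
\bibitem{GP} E. Gwynne, J. Pfeffer, KPZ formulas for the Liouville quantum gravity metric, \emph{Trans. Amer. Math. Soc.} 375 (2022).
\bibitem{Kah} J.-P. Kahane, Sur le chaos multiplicatif, \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985).
\bibitem{Mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.
\bibitem{RR} B. Rajput, J. Rosi\'nski, Spectral representations of infinitely divisible processes, \emph{Probab. Theory Related Fields} 82 (1989).
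\bibitem{RSV} R. Rhodes, J. Sohier, V. Vargas, L\'evy multiplicative chaos and star scale invariant random measures, \emph{Ann. Probab.} 42 (2014).
\bibitem{RV} R. Rhodes, V. Vargas, KPZ formula for log-infinitely divisible multifractal random measures, \emph{ESAIM Probab. Stat.} 15 (2011).
\bibitem{SL} Z.-S. She, E. L\'ev\^eque, Universal scaling laws in fully developed turbulence, \emph{Phys. Rev. Lett.} 72 (1994).
\end{thebibliography}
\end{document}
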